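\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathfrak M}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bn}{\mathbf n}
\newcommand{\bh}{\mathbf h}
\newcommand{\bw}{\mathbf w}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
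\newcommand{\bt}{\mathbf t}
\newcommand{\bi}{\mathbf i}

\title{\bfseries Dynamical Chowla conjecture for split polynomials\\
in almost polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chowla's conjecture predicts that the Liouville function cancels along the values of a non-square polynomial. For polynomials of degree $d$, Birch's method proves this, its dynamical form and the Bateman--Horn formula when the number of variables is exponential in $d$. We prove all three for sums $F(\bx)+G(\by)$ of two arbitrary polynomials of large degree $d$ and Birch rank at least $d^{C(\log\log d)^2}$. The main step shows that the values of any polynomial of this rank on $[N]^n$ do not concentrate on a set of $N^{d-d/\log\log d}$ integers. Its proof uses small arithmetic Kakeya sets in place of Weyl differencing.
\end{abstract}

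\section{Introduction}

For an integer $t\ne0$, write $\Omega(t)$ for the total number of prime factors of $|t|$, and put $\Omega(0)=0$. Let $\lambda=(-1)^\Omega$ and $[N]=\{1,\dots,N\}$. The multivariate form of Chowla's conjecture \cite{Chowla} asserts that
\begin{equation}\label{eq:chowla}
 \lim_{N\to\infty}\frac1{N^k}\sum_{\bn\in[N]^k}\lambda(P(\bn))=0
\end{equation}
unless $P\in\Z[X_1,\dots,X_k]$ is a constant multiple of a square. Let $(X,\nu,T)$ be a uniquely ergodic topological dynamical system, $x\in X$ and $f\in C(X)$. Bergelson and Richter \cite[Corollary 1.16]{BR} showed that
\begin{equation}\label{eq:dyn}
 \lim_{N\to\infty}\frac1{N^k}\sum_{\bn\in[N]^k}f\bigl(T^{\Omega(P(\bn))}x\bigr)=\int_Xf\dd\nu
\end{equation}
for $k=1$ and $P(n)=qn+a$. The rotation on two points turns \eqref{eq:dyn} into \eqref{eq:chowla}. Wang and Yi conjectured \eqref{eq:dyn} for general $P$, perfect powers excepted; see \cite[Section 1]{WY}.

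The \emph{Birch rank} $\B(H)$ of a form $H$ is the codimension of its complex critical locus $\Crit(H)=\{\nabla H=0\}$. The Birch rank of a polynomial $P$ of degree $d$ is that of its leading form $P_d$. Destagnol and Sofos \cite{DS2} proved \eqref{eq:chowla} for nonsingular forms in more than $(d-1)2^d$ variables. Wang and Yang \cite{WY} proved \eqref{eq:dyn} when
\begin{equation}\label{eq:old}
 \B(P)>(d-1)2^{d-1}.
\end{equation}
For $d\ge3$, the same condition gives the Bateman--Horn formula for the prime values of $P$ \cite{DS1}. The factor $2^d$ comes from the Weyl differencing in Birch's theorem \cite{Birch}. It is still present in the recent refinement of that theorem by Diao and Wurzinger \cite{DW}, although Hase-Liu \cite{HL} has removed it over function fields with large constant field. For signed sums of $d$th powers, Wang and Yang need only about $d^2/2$ variables, because the exponential sum is then a product of sums in one variable.

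We show that a single splitting into two arbitrary pieces already brings the number of variables close to a power of $d$.

\subsection{Main results for split polynomials}

\begin{definition}
A polynomial $P$ of degree $d$ is \emph{split of rank at least $R$} if its variables can be partitioned into $\bx,\by,\bz$ so that
\[
 P=F(\bx,\bz)+G(\by,\bz),
\]
where $F,G$ are integer polynomials of degree $d$, and $F(\bx,\mathbf0)$ and $G(\by,\mathbf0)$ have degree $d$ and Birch rank at least $R$. The tuple $\bz$ may be empty.
\end{definition}

Thus the only structural requirement is that no monomial involves both $\bx$ and $\by$. Throughout, $C$ and $d_0$ are sufficiently large absolute constants, and
\[
 R(d)=d^{\,C(\log\log d)^2}.
\]

\begin{theorem}\label{thm:dyn}
Let $P\in\Z[X_1,\dots,X_k]$ have degree $d\ge d_0$ and be split of rank at least $R(d)$. Then \eqref{eq:dyn} holds for every uniquely ergodic system $(X,\nu,T)$, every $x\in X$ and every $f\in C(X)$. In particular, \eqref{eq:chowla} holds.
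\end{theorem}

Extend the von Mangoldt function $\Lambda$ evenly to $\Z$, with $\Lambda(0)=0$.

\begin{theorem}\label{thm:primes}
For $P$ as in Theorem~\ref{thm:dyn},
\begin{equation}\label{eq:BH}
 \lim_{N\to\infty}\frac1{N^k}\sum_{\bn\in[N]^k}\Lambda(P(\bn))
 =\prod_p\frac{1-p^{-k}\#\{\bn\bmod p:P(\bn)\equiv0\}}{1-1/p}.
\end{equation}
The product converges absolutely, and proper prime powers contribute nothing to the limit.
\end{theorem}

Taking $P=F+G+1$ with $F,G$ homogeneous, so that $P(\mathbf0)=1$, gives a concrete case.

\begin{corollary}
Let $F,G$ be any nonsingular integral forms of degree $d\ge d_0$ in $n\ge R(d)$ variables. Then
\[
 \sum_{\bx,\by\in[N]^n}\lambda\bigl(F(\bx)+G(\by)+1\bigr)=o(N^{2n}),
\]
and infinitely many primes have the form $|F(\bx)+G(\by)+1|$.
\end{corollary}

\subsection{The values of a general polynomial}

Under \eqref{eq:old}, Birch's theorem shows that a polynomial takes $\gg N^d$ distinct values on a box of side $N$. Our substitute for this fact has no splitting hypothesis.

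\begin{theorem}\label{thm:values}
Let $F\in\Z[X_1,\dots,X_n]$ have degree $d\ge d_0$ and $\B(F)\ge R(d)$. For any sets $A_N\subset\Z$ with $|A_N|\le N^{d-d/\log\log d}$,
\[
 \#\{\bx\in[N]^n:F(\bx)\in A_N\}=o(N^n).
\]
The polynomial $F$ may depend on $N$, provided that its leading form is fixed and its coefficients have size $N^{O(1)}$.
\end{theorem}

Theorems~\ref{thm:dyn} and \ref{thm:primes}, but not Theorem~\ref{thm:values}, also use the recent theorem of OpenAI \cite{OAI} that
\begin{equation}\label{eq:QRH}
 L(s,\chi)\ne0\qquad(\Re s>7/8)
\end{equation}
for every Dirichlet character $\chi$. We have not been able to remove the splitting hypothesis at this rank, or to replace $R(d)$ by a fixed power of $d$. The constants are not optimized, so the gain over \eqref{eq:old} concerns large $d$.

\subsection{Main ideas in the proofs}

For a split polynomial, the distribution of the values with $\bz$ fixed is a convolution. The circle method can therefore tolerate the loss of a small power of $N^d$ in the density of each factor. Section~\ref{sec:circle} makes this into a criterion.

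To prove Theorem~\ref{thm:values}, we restrict $F$ to a random affine lattice of dimension $s\asymp(\log\log d)^2$ and count the restrictions in two ways. If $F$ often takes values in a set of size about $N^E$, a sieve argument confines many restrictions to a family of about $N^{\binom{E+s}{s+1}}$ polynomials.

In the other direction, the restriction is nearly uniform modulo one integer $K$ of size a small power of $N$. We need this simultaneously for $K,K+1,\dots,K+J-1$, with $J$ almost as large as $d$. Modulo $K+j$, a translation by $\alpha-K\beta$ is a translation by $\alpha+j\beta$. Hence each modulus sees a different projection of a set of pairs $(\alpha,\beta)$. A Kakeya set has a few large projections and many small ones. If some residues could be predicted from the others, then the small projections would determine too much about the large ones. Repeating this $O(\log\log d)$ times gives the required independence.

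The Kakeya sets are built from quadratic residues, as in Green and Ruzsa \cite[Section 5]{GR}. The prediction argument is modelled on the reconstruction method of Nisan and Wigderson \cite{NW} and Trevisan \cite{Trevisan}. The sieve argument is in the spirit of Gallagher's larger sieve \cite{Gallagher}.

\section{Circle method}\label{sec:circle}

In this section $P=F(\bx,\bz)+G(\by,\bz)$ has degree $d\ge2$ and is split of rank at least $8$. Put $M=N^d$, $\varepsilon_0=10^{-3}$ and $e(t)=\exp(2\pi it)$. Fix $\bz$ with entries in $[N]$. Let $\sigma_1,\sigma_2$ be the distributions of $F(\bx,\bz)$ and $G(\by,\bz)$ when the entries of $\bx,\by$ are uniform in $[N]$. They are supported on $[-C_0M,C_0M]$ for some $C_0=C_0(P)$. Let $\sigma_i'$ be the restriction of $\sigma_i$ to
\[
 \{u\in\Z:\sigma_i(u)\le M^{-1+\varepsilon_0}\}.
\]
Implied constants may depend on $P$, but not on $\bz$. We write $\widehat\psi(\alpha)=\sum_u\psi(u)e(\alpha u)$. A starred sum is over reduced residues, $\tau$ is the divisor function, and $q\sim Q$ means $Q\le q<2Q$.

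\begin{proposition}\label{prop:criterion}
Suppose that, uniformly in $\bz$,
\begin{equation}\label{eq:criterion}
 \sigma_1'(\Z)\to1\quad\text{and}\quad\sigma_2'(\Z)\to1\qquad(N\to\infty).
\end{equation}
Then the conclusions of Theorems~\ref{thm:dyn} and \ref{thm:primes} hold for $P$.
\end{proposition}

The proof needs three lemmas. The first is stated for $F$, and applies equally to $G$. Let $S(a/q)$ be the mean of $e(aF(\bx,\bz)/q)$ over $\bx\bmod q$. Let $\rho(q)$ be the maximum over $c$ of the proportion of $\bx\bmod q$ with $F(\bx,\bz)\equiv c\pmod q$. Write $q=q_1q_2$ with $q_1$ squarefree, $q_2$ squarefull and $(q_1,q_2)=1$.

\begin{lemma}\label{lem:local}
The following estimates hold.
\begin{enumerate}
\item[(i)] $S(a/q)\ll q_1^{-3}$ if $(a,q)=1$.
\item[(ii)] $\rho(p)\ll1/p$, and $\sum q^{1/(8d^2)}\rho(q)\ll1$, the sum being over squarefull $q$.
\item[(iii)] $\sigma_1(c+q\Z)\ll q^{-1/d^2}+N^{-1/2}$ for all $c$ and $q$.
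\item[(iv)] If $\mathcal C$ is a cube of side at least $N^{1/2}$ inside the range of $\bx$, and $|u|\le C_0M$, then $\sum_{\bx\in\mathcal C}\Lambda(u+F(\bx,\bz))\ll|\mathcal C|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leading form $H$ of $F(\cdot,\bz)$ is independent of $\bz$. By Bertini's theorem it is nonsingular on some rational subspace of dimension $8$. For all but finitely many $p$, Deligne's bound \cite[Th\'eor\`eme 8.4]{Deligne} on each coset of this subspace gives $|S(a/p)|\le(d-1)^8p^{-4}$. This proves (i), and shows that $F$ lies in each class modulo $p$ with density $1/p+O(p^{-4})$. Each coset contains $O(1)$ critical points modulo $p$, so Hensel's lemma gives $\rho(p^2)\ll p^{-2}$.

Choose an integer vector $\bv$ with $H(\bv)\ne0$. Suppose that $F(\bx+t\bv,\bz)\equiv c\pmod q$ for distinct $t_0,\dots,t_d\in[V]$. Taking divided differences shows that $q$ divides $H(\bv)\prod_{i<j}(t_i-t_j)$. This is impossible if $|H(\bv)|V^{d^2}<q$. For such $V$, averaging over $t\in[V]$ gives $\rho(q)\le d/V$ and $\sigma_1(c+q\Z)\ll1/V+V/N$. This proves (iii). It also gives
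\[
 \rho(p^j)\ll\min\{p^{-2},p^{-j/d^2}\}\le p^{-3/2-j/(4d^2)}\qquad(j\ge2),
\]
and (ii) follows by multiplicativity.

For (iv), apply Selberg's sieve with the primes $p_0<p\le N^{1/20}$, where $p_0$ is a large constant. The local densities are $1/p+O(p^{-4})$, and the remainder for a modulus $q$ is $O(q|\mathcal C|N^{-1/2})$. Hence $O(|\mathcal C|/\log N)$ points survive, and each has weight $O(\log N)$. There are $O(N^{1/20}\log N)$ relevant powers of the sifting primes. Each is attained at $O(|\mathcal C|N^{-1/2})$ points, so these are negligible.
\end{proof}

The moment computation in the next proof is of the kind used in \cite{MV,BM}.

\begin{lemma}\label{lem:farey}
There is $\eta=\eta(d)\in(0,1)$ with the following property. If $\psi_i:\Z\to\C$ satisfy $|\psi_i|\le\sigma_i'$, and $1\le Q\le M^{1/3}$, then
\[
 \sum_{q\sim Q}\ \sideset{}{^*}\sum_{a\bmod q}|\widehat\psi_1(a/q)\widehat\psi_2(a/q)|\ll Q^{1-\eta}.
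\]
\end{lemma}

\begin{proof}
Put $\mathcal E_\psi(q)=\sum_a^*|\widehat\psi(a/q)|^2$. If $|\psi|\le\pi$, then orthogonality gives
\begin{equation}\label{eq:collision}
 \mathcal E_\psi(q)\le q\sum_{u\equiv v\ (q)}\pi(u)\pi(v).
\end{equation}

\medskip\noindent\emph{The case $Q\le N^{1/5}$.}
By Cauchy--Schwarz and symmetry, it suffices to bound $\sum_{q\sim Q}\mathcal E_{\psi_1}(q)$. By \eqref{eq:collision} we have $\mathcal E_{\psi_1}(q)\ll q\rho(q)$. So Lemma~\ref{lem:local}(ii) shows that the moduli with $q_2>Q^{1/10}$ contribute $\ll Q^{1-1/(80d^2)+o(1)}$.

Let $\Gamma$ be the set of reduced fractions with the remaining denominators. A difference of two of them has denominator at most $4Q^2$, with squarefull part at most $Q^{1/5}$. Since $\widehat\sigma_1(a/r)=S(a/r)+O(r/N)$, Lemma~\ref{lem:local}(i) gives
\[
 \max_{\alpha\in\Gamma}\sum_{\alpha'\in\Gamma}|\widehat\sigma_1(\alpha-\alpha')|
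 \ll\sum_{r_2\le Q^{1/5}}r_2\sum_{r_1\ge1}r_1^{-2}+\frac{Q^4}N\ll Q^{2/5}.
\]
This bounds the norm of the Gram matrix of the functions $e(\alpha u)$, $\alpha\in\Gamma$, in $L^2(\sigma_1)$. As $\psi_1/\sigma_1$ has norm at most $1$, we get $\sum_{\alpha\in\Gamma}|\widehat\psi_1(\alpha)|^2\ll Q^{2/5}$.

\medskip\noindent\emph{The case $Q>N^{1/5}$.}
Now $M^{o(1)}=Q^{o(1)}$. Suppose that $|\psi|\le\pi$, where $\pi$ has mass at most $1$ and is supported on $[-C_0M,C_0M]$. Then \eqref{eq:collision} and the divisor bound give
\begin{equation}\label{eq:trivial}
 \sum_{q\sim Q}\mathcal E_\psi(q)\ll Q^{1+o(1)}\pi(\Z)^2+Q^2\max_u\pi(u).
\end{equation}
For $\psi_2$ this is $\ll Q^{1+o(1)}$.

We decompose $\sigma_1'$ greedily. While the remaining measure $\sigma$ has mass at least $M^{-\varepsilon_0}$, choose a class $c_0+q_0\Z$ with $q_0\le M$ that maximizes $q_0^{9/10}\sigma(c_0+q_0\Z)$, and remove it. Comparison with the modulus $1$ gives
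\[
 M^{-\varepsilon_0}\le q_0^{9/10}\sigma(c_0+q_0\Z)\ll q_0^{-1/10}M^{\varepsilon_0},
\]
so $q_0\ll M^{20\varepsilon_0}$. Let $\pi$ be the removed piece, normalized to have mass $1$. Then
\begin{equation}\label{eq:piece}
 \max_u\pi(u)\ll M^{-1+20\varepsilon_0},\qquad
 \pi(c+r\Z)\le\Bigl(\frac{(r,q_0)}r\Bigr)^{9/10}\quad(r<2Q),
\end{equation}
the second bound by maximality. The part of $\psi_1$ left over at the end is acceptable, by \eqref{eq:trivial} and Cauchy--Schwarz. The removed masses sum to at most $1$. We may therefore assume that $|\psi_1|\le\pi$ with $\pi$ as in \eqref{eq:piece}. Then \eqref{eq:trivial} is $\ll Q^{1+o(1)}$ for $\psi_1$ also.

Let $\mathcal Q=\{q\sim Q:(q,q_0)\le Q^{1/10}\}$. By \eqref{eq:collision} and Lemma~\ref{lem:local}(iii),
\begin{equation}\label{eq:badq}
 \sum_{q\sim Q,\ q\notin\mathcal Q}\mathcal E_{\psi_2}(q)
 \ll Q^2M^{-1+\varepsilon_0}+Q^{1+o(1)}\sum_{\substack{r\mid q_0\\r>Q^{1/10}}}\max_c\sigma_2(c+r\Z)
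 \ll Q^{1-1/(10d^2)+o(1)}.
\end{equation}
For $q\in\mathcal Q$, put $g_q(u)=\sum_a^*\widehat\psi_1(a/q)e(-au/q)$. The formula for Ramanujan sums and \eqref{eq:piece} give
\[
 |g_q(u)|\le\sum_{r\mid q}r\,\pi(u+r\Z)\le\tau(q)q^{1/10}(q,q_0)^{9/10}\ll Q^{1/5}.
\]
Choose the integer $l\ge1$ with $Q^{3l}\le M<Q^{3l+3}$, so that $l=O_d(1)$. Expand $|\sum_{q\in\mathcal Q}g_q|^{2l}$. Each term has period $O(Q^{2l})$. It has mean zero unless the product of its $2l$ moduli is squarefull, and there are $\ll Q^{l+o(1)}$ terms of this kind. Hence
\[
 \sum_{|u|\le C_0M}\Bigl|\sum_{q\in\mathcal Q}g_q(u)\Bigr|^{2l}
 \ll Q^{2l/5}\bigl(MQ^{l+o(1)}+Q^{4l}\bigr)\ll MQ^{7l/5+o(1)}.
\]
Now $\mathcal E_{\psi_1}(q)=\sum_u\psi_1(u)\overline{g_q(u)}$. H\"older's inequality, \eqref{eq:piece} and $M<Q^{6l}$ yield
\begin{equation}\label{eq:goodq}
 \sum_{q\in\mathcal Q}\mathcal E_{\psi_1}(q)\ll\bigl(M^{20\varepsilon_0}Q^{7l/5+o(1)}\bigr)^{1/(2l)}\ll Q^{4/5}.
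\end{equation}
The lemma follows from \eqref{eq:trivial}, \eqref{eq:badq} and \eqref{eq:goodq} by Cauchy--Schwarz.
\end{proof}

Fix a smooth function $w$ with compact support in $\R\setminus\{0\}$. Let $b=\Lambda$, or let $b=g\circ\Omega$ with $g$ bounded. Define
\[
 B_N(\alpha)=\sum_{n\in\Z}b(n)w(n/M)e(-\alpha n),\qquad U=M^{1/20}.
\]
By Dirichlet's theorem, every $\alpha\in\T=\R/\Z$ can be written as
\begin{equation}\label{eq:dirichlet}
 \alpha=a/q+\gamma/M,\qquad(a,q)=1,\quad q\le M/U,\quad|\gamma|\le U/q.
\end{equation}

\begin{lemma}\label{lem:expsum}
For $\alpha$ as in \eqref{eq:dirichlet},
\[
 B_N(\alpha)\ll M^{99/100}+\mathbf1_{q\le U}\,\frac{M}{q^{1-o(1)}(1+|\gamma|)^2}.
\]
If $b=\Lambda$ and $q\le U$, then
\begin{equation}\label{eq:Lambda}
 B_N(\alpha)=M\frac{\mu(q)}{\varphi(q)}\int_\R w(t)e(-\gamma t)\dd t+O(M^{99/100}).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we may assume that $w$ is supported in $(0,\infty)$. For $n\ll M$, Fourier expansion of $g$ and Parseval's identity give
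\begin{equation}\label{eq:xi}
 g(\Omega(n))=\int_{|\xi|=1}\xi^{\Omega(n)}\widetilde g(\xi)\,|\mathrm d\xi|,\qquad
 \|\widetilde g\|_1\ll(\log M)^{1/2}.
\end{equation}

\medskip\noindent\emph{The case $q>U$.}
We use Vinogradov's estimates \cite[Chapter 13]{IK}. If $|\alpha-a/q|\le q^{-2}$ and $(a,q)=1$, then
\begin{align}
 \sum_{n\le Y}\Lambda(n)e(\alpha n)&\ll\bigl(Yq^{-1/2}+Y^{4/5}+(Yq)^{1/2}\bigr)\log^4(2Yq),\label{eq:V1}\\
 \sum_{m\sim Y}\ \sum_{l\ll M/Y}c_mc_l'\,e(\alpha ml)&\ll M^{1+o(1)}\Bigl(\frac1Y+\frac YM+\frac1q+\frac qM\Bigr)^{1/2}\label{eq:V2}
\end{align}
for bounded $c_m,c'_l$. The first settles $b=\Lambda$. By \eqref{eq:xi}, it remains to treat $b=\xi^\Omega$. Put $V=U^{1/2}$, and let $P^+$ and $P^-$ denote the largest and smallest prime factor.

First consider $n=mp$ with $p=P^+(n)$ and $m\le V$. Choose a reduced fraction $a'/q'$ with $q'\le2q$ and $|m\alpha-a'/q'|\le1/(2qq')$. Comparison with $ma/q$ shows that $q'\ge q/(2m)$. By \eqref{eq:V1} and partial summation, these $n$ contribute
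\[
 \ll M^{o(1)}\sum_{m\le V}\bigl(M(mU)^{-1/2}+(M/m)^{4/5}\bigr)\ll M^{1+o(1)}U^{-1/4}.
\]
Every other $n$ is uniquely $ml$ with $m/P^+(m)\le V<m$, $l>1$ and $P^+(m)\le P^-(l)$. Here $V<m\le(Vn)^{1/2}$. We separate the condition $P^+(m)\le P^-(l)$ by Fourier expansion, at a cost of $O(\log M)$, and the weight by Mellin inversion. Then \eqref{eq:V2} again gives $M^{1+o(1)}U^{-1/4}\ll M^{99/100}$.

\medskip\noindent\emph{The case $q\le U$.}
By \eqref{eq:QRH} and the explicit formula, the prime number theorem for characters modulo $q$ has error $O(M^{9/10})$ in the range $n\ll M$. Expansion in characters and partial summation cost a factor $q^{1/2}(1+|\gamma|)\le2U$. This proves \eqref{eq:Lambda}, and hence the bound for $b=\Lambda$.

Next, $\sum_n\xi^{\Omega(n)}\chi(n)n^{-s}=L(s,\chi)^\xi\,\Xi(s)$, where $\Xi$ is holomorphic and uniformly bounded for $\Re s\ge3/4$. For nonprincipal $\chi$, \eqref{eq:QRH} and the Borel--Carath\'eodory and three circles theorems give $L(s,\chi)^\xi\ll(q(|s|+2))^{o(1)}$ on $\Re s\ge0.89$. Perron's formula then gives
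\begin{equation}\label{eq:nonprincipal}
 \sum_{n\le t}\xi^{\Omega(n)}\chi(n)\ll M^{9/10}\qquad(t\ll M).
\end{equation}
The same argument for $\zeta$ gives
\[
 \sum_{n\le t}\xi^{\Omega(n)}=\frac1{2\pi i}\int_{\mathcal H}\zeta(s)^\xi\,\Xi(s)\frac{t^s}s\dd s+O(M^{9/10}).
\]
Here $\mathcal H$ runs from $0.89$ along the real axis, circles $1$ at distance $1/\log M$, and returns. On $\mathcal H$ we have $\zeta(s)^\xi\,\Xi(s)\ll|s-1|^{-1}$. So the $j$th derivative of the main term is $O(t^{1-j}/\log M)$, for $j=2,3$ and $M/U\ll t\ll M$. By \eqref{eq:xi}, in this range
\[
 \sum_{n\le t}g(\Omega(n))=I(t)+O(M^{9/10+o(1)}),\qquad I^{(j)}(t)\ll t^{1-j}\quad(j=2,3).
\]
Since $g$ is bounded, $I(2t)-I(t)\ll t$, and so $I'(t)\ll1$ as well. Integrating by parts twice, we find for $r\le U$ that
\begin{equation}\label{eq:principal}
 \sum_mg(\Omega(rm))\,w\Bigl(\frac{rm}M\Bigr)e\Bigl(-\frac{\gamma rm}M\Bigr)
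 \ll\frac M{r(1+|\gamma|)^2}+(1+|\gamma|)M^{9/10+o(1)}.
\end{equation}
Here the preceding estimates were applied to a shift of $g$.

Split $B_N(\alpha)$ according to $r=(n,q)$, and expand in characters modulo $q/r$. By \eqref{eq:xi} and \eqref{eq:nonprincipal}, the nonprincipal characters contribute $\ll UM^{9/10+o(1)}$. The principal character has coefficient $\mu(q/r)/\varphi(q/r)$. Remove its coprimality condition by M\"obius inversion and apply \eqref{eq:principal}. Summing over $r\mid q$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Take $b=\Lambda$ or $b(n)=f(T^{\Omega(n)}x)-\int f\dd\nu$, and put
\[
 A_w=\frac1{N^k}\sum_{\bn\in[N]^k}b(P(\bn))\,w\Bigl(\frac{P(\bn)}M\Bigr)
 =\mathbb E_{\bz}\sum_{u,v}\sigma_1(u)\sigma_2(v)\,b(u+v)\,w\Bigl(\frac{u+v}M\Bigr).
\]
By \eqref{eq:criterion}, replacing each $\sigma_i$ by $\sigma_i'$ changes this by $o(1)$. For $b=\Lambda$ we use Lemma~\ref{lem:local}(iv) here. After this replacement, the $M^{1/2+o(1)}$ proper prime powers contribute $o(1)$. We have
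\[
 A_w=\mathbb E_{\bz}\int_\T B_N(\alpha)\,\widehat{\sigma_1'}(\alpha)\,\widehat{\sigma_2'}(\alpha)\dd\alpha+o(1).
\]

For fixed $Q$, let $\M(Q)$ be the set of $a/q+\gamma/M$ with $q\le Q$ and $|\gamma|\le Q$. Apply Lemma~\ref{lem:expsum} outside $\M(Q)$. By Parseval's identity, its first term contributes $\ll M^{99/100}M^{-1+\varepsilon_0}=o(1)$. Its second term contributes
\[
 \ll\int_\R\ \sum_{\substack{q\le U\\\max(q,|\gamma|)>Q}}q^{-1+o(1)}\sideset{}{^*}\sum_{a\bmod q}
 \Bigl|\bigl(\widehat{\sigma_1'}\,\widehat{\sigma_2'}\bigr)\Bigl(\frac aq+\frac\gamma M\Bigr)\Bigr|\frac{\mathrm d\gamma}{(1+|\gamma|)^2}\ll Q^{-\eta/2},
\]
by Lemma~\ref{lem:farey} with $\psi_i(u)=\sigma_i'(u)e(\gamma u/M)$. Since $B_N\ll M$ and $\M(Q)$ has measure $O_Q(1/M)$, we may restore $\sigma_i$ on $\M(Q)$. Thus
\[
 A_w=\int_{\M(Q)}B_N(\alpha)\,\frac1{N^k}\sum_{\bn\in[N]^k}e(\alpha P(\bn))\dd\alpha+O(Q^{-\eta/2})+o(1).
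\]

Let $N\to\infty$ and then $Q\to\infty$. In the dynamical case, $b$ has mean zero on every arithmetic progression, by the theorem of Bergelson and Richter. Partial summation gives $B_N=o(M)$ on $\M(Q)$, so $A_w\to0$. For $b=\Lambda$, we use \eqref{eq:Lambda}, Riemann sums in each residue class, and Fourier inversion. These give
\[
 A_w\longrightarrow\sum_{q\ge1}\frac{\mu(q)}{\varphi(q)q^k}\sideset{}{^*}\sum_{a\bmod q}\ \sum_{\bn\bmod q}e\Bigl(\frac{aP(\bn)}q\Bigr)\cdot\int_{[0,1]^k}w(P_d(\bu))\dd\bu.
\]
The series converges absolutely by Lemma~\ref{lem:local}(i), and its Euler product is the one in \eqref{eq:BH}.

Finally, take $0\le w\le1$ with $w(t)=1$ for $\delta\le|t|\le2C_0$. The set $\{\bu\in[0,1]^k:|P_d(\bu)|\le2\delta\}$ is covered by finitely many cubes whose total volume tends to $0$ with $\delta$. So the cost of removing $w$ tends to $0$ with $\delta$. This is immediate for bounded $b$, and follows from Lemma~\ref{lem:local}(iv) for $b=\Lambda$.
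\end{proof}

\section{Proof of Theorem~\ref{thm:values}}\label{sec:values}

Let $H$ be the leading form of $F$. The degree $d$ is large and fixed, and $N\to\infty$. Put
\[
 \varepsilon=\frac1{\log\log d},\qquad\theta=\frac\varepsilon8,\qquad
 r=\lceil10\log\log d\rceil,\qquad L=\Bigl\lfloor\frac{\varepsilon d}{4r^2}\Bigr\rfloor.
\]
We use the rank hypothesis only in the form
\begin{equation}\label{eq:rank}
 \B(H)\ge\binom{d+2r^2}{2r^2},
\end{equation}
which holds for large $C$ because the right side is at most $(d+1)^{2r^2}$.

Choose an integer $K\in[N^\theta,2N^\theta]$ such that none of $K,\dots,K+d-1$ is divisible by the square of an integer exceeding $4d$. This excludes at most $N^\theta/4+O_d(N^{\theta/2})$ values of $K$. For $0\le j<d$, let $q_j$ now denote the product of the primes dividing $K+j$. Then $K\ll q_j\le2K$.

Let $\bx\in[N]^n$ and $\bh_1,\bh_2,\ldots\in[K]^n$ be independent and uniformly distributed. For $\bw\in\Z^t$, put
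\[
 Z(j,\bw)=F(\bx+w_1\bh_1+\dots+w_t\bh_t)\bmod q_j.
\]
For a finite set $S\subset\{0,\dots,d-1\}\times\Z^t$, let $Z_S=(Z(j,\bw))_{(j,\bw)\in S}$.

\begin{definition}
The random variable $Z_S$ is \emph{$\kappa$-spread} if, for every $\delta>0$,
\[
 \max_{|\mathcal A|\le K^{\kappa-\delta}}\PP(Z_S\in\mathcal A)\to0\qquad(N\to\infty).
\]
A finite set $W\subset\Z^t$ is \emph{$D$-free} if every function $W\to\C$ agrees with a polynomial of degree at most $D$. The set $S$ is $D$-free if each slice $\{\bw:(j,\bw)\in S\}$ is $D$-free.
\end{definition}

\subsection{One modulus}

The first lemma is a version of the known fact that the linear sections of a smooth hypersurface of large dimension are general; compare Starr \cite{Starr}.

\begin{lemma}\label{lem:jacobian}
If $W\subset\Z^t$ is $d$-free and $|W|\le\B(H)$, then the Jacobian matrix of the forms $H(\bx+\sum_iw_i\bh_i)$, $\bw\in W$, has generic rank $|W|$.
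\end{lemma}

\begin{proof}
Regard $(\bx,\bh_1,\dots,\bh_t)$ as a linear map $g:\C^{t+1}\to\C^n$. For $\omega=\sum_ic_i\bv_i^d$ in $\operatorname{Sym}^d\C^{t+1}$, the form $H_\omega(g)=\sum_ic_iH(g\bv_i)$ depends only on $\omega$, and does so linearly. The sets $\Crit(H_\omega)$ are cones, so their dimension is upper semicontinuous. Hence the points $[\omega]$ with $\operatorname{codim}\Crit(H_\omega)<\B(H)$ form a closed $\mathrm{GL}_{t+1}$-invariant subset of projective space. If it were nonempty, Borel's fixed point theorem would place a highest weight vector $\bv^d$ in it. But $H_{\bv^d}(g)=H(g\bv)$ has Birch rank $\B(H)$. So this set is empty.

The tensors $(1,\bw)^d$, $\bw\in W$, are linearly independent because $W$ is $d$-free. The locus where the Jacobian has rank less than $|W|$ is therefore the union of the sets $\Crit(H_\omega)$ over a projective space of dimension $|W|-1$. Its codimension is at least $\B(H)-|W|+1>0$.
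\end{proof}

\begin{lemma}\label{lem:one}
If $W$ is as in Lemma~\ref{lem:jacobian} and $S=\{j\}\times W$, then $Z_S$ is $|S|$-spread.
\end{lemma}

\begin{proof}
Put $q=q_j$ and $v=|W|$; we may assume $v\ge1$. The distribution of $(\bx,\bh_1,\dots,\bh_t)$ modulo $q$ is at most a constant multiple of the uniform distribution. So we may assume that it is uniform.

Choose a nonzero $v\times v$ minor of the Jacobian in Lemma~\ref{lem:jacobian}. It is the leading form of the corresponding minor $\mathcal J$ for $F$. Hence $\mathcal J$ vanishes modulo a prime $p\mid q$ with probability $O(1/p)$, uniformly in $N$. It follows that
\[
 \mathbb E\log\gcd(\mathcal J,q)\ll\sum_{p\mid q}\frac{\log p}p=o(\log q).
\]
So $\gcd(\mathcal J,q)\le q^{\delta/(2v)}$ with probability $1-o(1)$.

Fix all variables except the $v$ that index the columns of the minor. By B\'ezout's theorem, each value of $Z_S$ modulo $p$ is then taken at most $d^v$ times at points with $p\nmid\mathcal J$. Summing over the possible values of $\gcd(\mathcal J,q)$ gives
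\[
 \PP(Z_S\in\mathcal A)\le o(1)+|\mathcal A|\,\tau(q)\,d^{\,v\Omega(q)}q^{-v+\delta/2}.
\]
As $q$ is squarefree, $\tau(q)d^{\,v\Omega(q)}=q^{o(1)}$. The right side is therefore $o(1)$ if $|\mathcal A|\le K^{v-\delta}$.
\end{proof}

\subsection{Many moduli}

Put $J_0=1$ and $U_i=L/(2rJ_i)$. As long as $U_i\ge9$, let $Q_i$ be the largest product $3\cdot5\cdot7\cdots$ of the first odd primes with $Q_i^2\le U_i$, and put $J_{i+1}=Q_iJ_i$. Bertrand's postulate gives $Q_i^3>U_i^{1/2}$, so $U_{i+1}<U_i^{5/6}$. Since $U_0\le d$, the process stops after $m\le r$ steps, with
\begin{equation}\label{eq:J}
 L/(18r)<J_m\le L.
\end{equation}

\begin{lemma}\label{lem:kakeya}
Let $0\le i<m$ and $Q=Q_i$. For $\bu\in[L]^r$, let $\beta(\bu)\in\{0,\dots,Q-1\}^r$ be the reduction of $(u_1^2,\dots,u_r^2)$ modulo $Q$. For an integer $c$ with $|c|<QJ_i$, put
\[
 \pi_c(\bu)=\bu+c\beta(\bu),\qquad\vartheta(c)=3\prod_{p\mid Q,\ p\nmid c}(2/3)^r.
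\]
If $Q\mid c$, then $\pi_c$ is injective and its image is a product of $r$ sets of size $L$. In general the image has at most $\vartheta(c)L^r$ elements. Moreover,
\begin{equation}\label{eq:theta}
 \sum_{c=1}^{Q-1}\vartheta(c)\le\frac1{\log d}.
\end{equation}
\end{lemma}

\begin{proof}
The map $\pi_c$ acts on each coordinate separately. If $Q\mid c$, then $\pi_c(\bu)$ determines $\bu$ modulo $Q$, hence $\beta(\bu)$, and hence $\bu$.

In general, each coordinate of $\pi_c(\bu)$ lies in an interval of at most $L+Q^2J_i$ integers. Modulo a prime $p\mid Q$ with $p\nmid c$, it takes at most $(p+1)/2\le2p/3$ values. So it takes at most
\[
 (L+2Q^2J_i)\prod_{p\mid Q,\ p\nmid c}\frac23\le L\Bigl(1+\frac1r\Bigr)\prod_{p\mid Q,\ p\nmid c}\frac23
\]
values. Taking the $r$th power gives the bound on the image.

Since $Q\le d^{1/2}$, every prime factor of $Q$ is at most $\log d$. Also $(2/3)^r\le(\log d)^{-4}$. Hence the sum in \eqref{eq:theta} equals
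\[
 3\Bigl(\prod_{p\mid Q}\bigl(1+(p-1)(2/3)^r\bigr)-1\Bigr)\le3\bigl(\exp((\log d)^{-2})-1\bigr)\le\frac1{\log d}.\qedhere
\]
\end{proof}

Given $t$ and $v=(\alpha,\beta)\in\Z^r\times\Z^r$, write $\bh=(\bh_1,\dots,\bh_t)$ and
\[
 \bx_v=\bx+\sum_{l=1}^r(\alpha_l-K\beta_l)\bh_{t+l}.
\]

\begin{lemma}\label{lem:recurrence}
Let $Y\subset\Z^{2r}$ be a fixed finite set. Suppose that sets $\mathcal G_N$ satisfy
\[
 \limsup_{N\to\infty}\PP\bigl((\bx,\bh)\in\mathcal G_N\bigr)>0.
\]
Then there is an integer $\ell\ge1$ such that
\[
 \limsup_{N\to\infty}\PP\bigl((\bx_{\ell y},\bh)\in\mathcal G_N\text{ for all }y\in Y\bigr)>0.
\]
\end{lemma}

\begin{proof}
Pass to a sequence of $N$ on which the first probability is at least $\delta>0$. By the theorem of Furstenberg and Katznelson \cite{FK}, there is $V$ such that every subset of $[V]^{2r}$ of density at least $\delta/4$ contains a set $v+\ell Y$ with $1\le\ell\le V$.

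For fixed $v$, replacing $\bx$ by $\bx_v$ changes the joint distribution of $(\bx,\bh_1,\dots,\bh_{t+r})$ by $O(K^2/N)=o(1)$ in total variation. So the random set $\{v\in[V]^{2r}:(\bx_v,\bh)\in\mathcal G_N\}$ has expected density at least $\delta-o(1)$. With probability at least $\delta/2$ its density is at least $\delta/4$, and it then contains some $v+\ell Y$. One of the finitely many pairs $(v,\ell)$ occurs with probability bounded below for infinitely many $N$. Translating by $-v$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:many}
Let $0\le i\le m$, and let $\Sigma\subset\{0,\dots,d-1\}$ be an arithmetic progression with $J_i$ terms. Let $S\subset\Sigma\times\Z^t$ be a fixed $D$-free set, where
\[
 t+ir\le2r^2,\qquad D+irL\le d.
\]
Then $Z_S$ is $(1-i/\log d)|S|$-spread.
\end{proposition}

\begin{proof}
We use induction on $i$. For $i=0$ we have $|S|\le\binom{d+t}t\le\B(H)$ by \eqref{eq:rank}, and Lemma~\ref{lem:one} applies.

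Assume the statement for some $i<m$, and let $\Sigma$ and $S$ satisfy the hypotheses for $i+1$. Put $Q=Q_i$ and $\gamma=1-i/\log d$. Write
\[
 \Sigma=\{j_a:0\le a<QJ_i\},\qquad j_a=j_0+\Delta a.
\]
For $0\le c<Q$, let $S_c$ be the set of $(j_a,\bw)\in S$ with $a\equiv c\pmod Q$. Put
\[
 \kappa_c=\gamma|S_c|-\sum_{c'\ne c}\vartheta(c'-c)|S_{c'}|,\qquad\kappa=\sum_c\kappa_c.
\]
Since $\vartheta(c)$ depends only on $c$ modulo $Q$, \eqref{eq:theta} gives $\kappa\ge(\gamma-1/\log d)|S|$. So it suffices to show that $Z_S$ is $\kappa$-spread. Suppose that it is not.

\medskip\noindent\emph{Step 1: one class is predictable.}
There is $\delta>0$ such that, for infinitely many $N$, the variable $Z_S$ lies in a set of size at most $K^{\kappa-\delta}$ with probability at least $\delta$. The elements of this set having probability less than $K^{-\kappa+\delta/2}$ carry total mass $o(1)$. So, with probability at least $\delta/2$, the observed value of $Z_S$ has probability at least $K^{-\kappa+\delta/2}$.

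Factor the probability of the observed value as the product over $c$ of the conditional probability of $Z_{S_c}$, given $Z_{S_0},\dots,Z_{S_{c-1}}$. Put $\delta'=\delta/(2Q)$. Then there is a fixed $c$ such that, for infinitely many $N$, the $c$th factor is at least $K^{-\kappa_c+\delta'}$ with probability at least $\delta'$. Let $\mathcal G_N$ be the set of $(\bx,\bh)$ for which the $c$th factor is this large. We have shown that
\begin{equation}\label{eq:list}
 \text{on }\mathcal G_N,\ Z_{S_c}\text{ lies in a list of at most }K^{\kappa_c-\delta'}\text{ values determined by }Z_{S\setminus S_c}.
\end{equation}

\medskip\noindent\emph{Step 2: many translates are predictable.}
Apply Lemma~\ref{lem:recurrence} to the set $Y$ of points
\[
 y(\bu)=\bigl(\Delta\bu-j_c\,\beta(\bu),\ \beta(\bu)\bigr),\qquad\bu\in[L]^r.
\]
We obtain $\ell\ge1$ such that the event
\begin{equation}\label{eq:event}
 (\bx_{\ell y(\bu)},\bh)\in\mathcal G_N\quad\text{for all }\bu\in[L]^r
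\end{equation}
has probability bounded below for infinitely many $N$. Since $K\equiv-j_a\pmod{q_{j_a}}$, we have
\[
 \Delta\bu-j_c\beta(\bu)-K\beta(\bu)\equiv\Delta\,\pi_{a-c}(\bu)\pmod{q_{j_a}}.
\]
So replacing $\bx$ by $\bx_{\ell y(\bu)}$ turns $Z(j_a,\bw)$ into the value of $Z$ at
\begin{equation}\label{eq:site}
 \bigl(j_a,\ (\bw,\ell\Delta\,\pi_{a-c}(\bu))\bigr)\in\Sigma\times\Z^{t+r}.
\end{equation}

\medskip\noindent\emph{Step 3: counting.}
Let $S^*$ be the set of points \eqref{eq:site} with $(j_a,\bw)\in S_c$ and $\bu\in[L]^r$. Define $S^\dagger$ in the same way from $S\setminus S_c$. By Lemma~\ref{lem:kakeya},
\[
 |S^*|=L^r|S_c|,\qquad|S^\dagger|\le L^r\sum_{c'\ne c}\vartheta(c'-c)|S_{c'}|.
\]
There are at most $(2K)^{|S^\dagger|}$ values of $Z_{S^\dagger}$. Each of them determines the lists \eqref{eq:list} for all $L^r$ translates. Hence, on the event \eqref{eq:event}, the variable $Z_{S^*}$ lies in a set of size at most
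\[
 (2K)^{|S^\dagger|}K^{L^r(\kappa_c-\delta')}\ll K^{\gamma|S^*|-\delta'L^r}.
\]
Thus $Z_{S^*}$ is not $\gamma|S^*|$-spread.

On the other hand, the $j_a$ with $a\equiv c\pmod Q$ form a progression with $J_i$ terms. Each slice of $S^*$ is the product of a $D$-free set with $r$ sets of $L$ integers, so $S^*$ is $(D+rL)$-free. The induction hypothesis therefore applies to $S^*$, with $t+r$ in place of $t$. This is a contradiction.
\end{proof}

\subsection{Polynomials with many values in a small set}

\begin{lemma}\label{lem:sieve}
Fix positive integers $s,E$ and real numbers $\delta,\eta>0$, and let $V\to\infty$. Let $A$ be a set of at most $V^E$ integers, each of size $V^{O(1)}$. Let $\phi\in\Z[w_1,\dots,w_s]$ be a random polynomial of degree at most $d$. Suppose that $\PP(\phi(\bt)\in A)\ge\delta$, where $\bt$ is uniform in $[V]^s$ and independent of $\phi$. Then there is a set $\mathcal F$ of polynomials with
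\[
 |\mathcal F|\le V^{\binom{E+s}{s+1}+\eta},\qquad\PP(\phi\in\mathcal F)\ge\delta^{(d+1)^s}-o(1).
\]
\end{lemma}

\begin{proof}
Choose independent uniform nodes $t_{a,l}\in[V]$, for $1\le a\le s$ and $0\le l\le d$. They are distinct with probability $1-o(1)$. For $\bi\in\{0,\dots,d\}^s$, put $\bt_\bi=(t_{1,i_1},\dots,t_{s,i_s})$ and $|\bi|=i_1+\dots+i_s$. Apply Jensen's inequality once in each coordinate, and then to the average over $\phi$. This shows that all the values $\phi(\bt_\bi)$ lie in $A$ with probability at least $\delta^{(d+1)^s}$.

Let $A_\bi$ be the set of $u\in A$ such that
\[
 u\equiv\phi(\bt_\bi)\pmod{t_{a,i_a}-t_{a,l}}\qquad(1\le a\le s,\ 0\le l<i_a).
\]
Condition on $\phi$ and $\bt_\bi$, with $\phi(\bt_\bi)\in A$. The $|\bi|$ moduli are then independent, and each takes any given value with probability at most $1/V$. By the divisor bound, a given $u\ne\phi(\bt_\bi)$ lies in $A_\bi$ with probability at most $V^{-|\bi|+o(1)}$. Put $\eta'=\eta/(d+1)^s$. By Markov's inequality, outside an event of probability $o(1)$,
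\[
 \phi(\bt_\bi)\in A\quad\Longrightarrow\quad|A_\bi|\le V^{\max(E-|\bi|,0)+\eta'}.
\]
We can therefore fix distinct nodes for which, with probability at least $\delta^{(d+1)^s}-o(1)$, all the values $\phi(\bt_\bi)$ lie in $A$ and all these bounds hold. Let $\mathcal F$ be the set of such $\phi$.

Modulo $t_{a,i_a}-t_{a,l}$ we have $\phi(\bt_\bi)\equiv\phi(\bt_{\bi'})$, where $\bi'$ is obtained from $\bi$ by replacing $i_a$ with $l$. So $A_\bi$ is determined by the values $\phi(\bt_{\bi'})$ with $|\bi'|<|\bi|$. Choose the values $\phi(\bt_\bi)\in A_\bi$ in order of increasing $|\bi|$. They determine $\phi$, and
\[
 \sum_{\bi}\max(E-|\bi|,0)\le\sum_{l=0}^{E-1}\binom{l+s}s=\binom{E+s}{s+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
Suppose that $|A_N|\le N^{(1-\varepsilon)d}$ and $\PP(F(\bx)\in A_N)\ge\delta>0$ for infinitely many $N$. We may assume that $A_N\subset F([N]^n)$. Put
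\[
 s=r^2,\qquad V=\lfloor N^{1-2\theta}\rfloor,\qquad E=\lceil(1-\varepsilon/2)d\rceil,\qquad D=d-r^2L\ge(1-\varepsilon/4)d.
\]
Then $|A_N|\le V^E$ for large $N$. Let $\phi(\bw)=F(\bx+w_1\bh_1+\dots+w_s\bh_s)$. Since $VK=o(N)$, we have $\PP(\phi(\bt)\in A_N)\ge\delta-o(1)$ for uniform $\bt\in[V]^s$. By Lemma~\ref{lem:sieve}, for every $\eta>0$ the polynomial $\phi$ lies in a set of size at most $N^{\binom{E+s}{s+1}+\eta}$, with probability bounded below along our sequence of $N$.

The simplex $W=\{\bw\in\Z_{\ge0}^s:w_1+\dots+w_s\le D\}$ is $D$-free, by Newton interpolation. Let $S=\{0,\dots,J_m-1\}\times W$. Since $m\le r\le\frac12\log d$, Proposition~\ref{prop:many} shows that $Z_S$ is $\frac12|S|$-spread. But $\phi$ determines $Z_S$, and $K\ge N^\theta$. Hence
\[
 \frac\theta2J_m\binom{D+s}s\le\binom{E+s}{s+1}.
\]
For large $d$ we have $E+s\le(1-\varepsilon/5)D$. Therefore
\[
 \frac\theta2J_m\le d\Bigl(\frac{E+s}D\Bigr)^s\le d\exp(-\varepsilon s/5)\le\frac d{(\log d)^{20}}.
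\]
However, \eqref{eq:J} gives $\theta J_m\ge c\,d/(\log\log d)^5$ for an absolute constant $c>0$. This is a contradiction when $d\ge d_0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:dyn} and \ref{thm:primes}}

Take $d_0$ so large that $1/\log\log d\le\varepsilon_0$ for $d\ge d_0$. For each $N$, choose $\bz=\bz_N$ to minimize $\sigma_1'(\Z)$. The polynomials $F(\cdot,\bz_N)$ have a fixed leading form of Birch rank at least $R(d)$, and their coefficients are $O(N^d)$. The set
\[
 A_N=\{u\in\Z:\sigma_1(u)>M^{-1+\varepsilon_0}\}
\]
has at most $N^{(1-\varepsilon_0)d}$ elements. Theorem~\ref{thm:values} gives $\sigma_1(A_N)\to0$, so $\sigma_1'(\Z)\to1$ uniformly in $\bz$. The same argument applies to $G$. Thus \eqref{eq:criterion} holds, and Proposition~\ref{prop:criterion} gives both theorems.\qed

\end{document}
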